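\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}

\title{Weak approximation on a K3 surface and twists of elliptic curves}
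\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quadratic twists of an elliptic curve $E$, each taken with a pair of points, are parametrized by the Kummer K3 surface of $E\times E$. A conjecture of Skorobogatov predicts that the rational points of any K3 surface over a number field are dense in its Brauer--Manin set. We prove this for the surface attached to the congruent number curve over $\Q(i)$: the K3 surface $z^2=(x^3-x)(y^3-y)$ satisfies weak approximation at all places. To our knowledge, no K3 surface with a rational point was known to satisfy weak approximation, even after discarding finitely many places. The proof rests on a general criterion for approximating pairs of local points on twists, which we then apply to curves with complex multiplication. As a by-product, for every elliptic curve over $\Q$ with full rational $2$-torsion we obtain simultaneous approximation at an explicit infinite set of primes.
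\end{abstract}

\maketitle

\section{Introduction}

\subsection{Twists of higher rank and Skorobogatov's conjecture}

Let $E:y^2=f(x)$ be an elliptic curve over a number field $K$, and write $E^{(d)}:dy^2=f(x)$ for its quadratic twists. For $K=\Q$, Goldfeld \cite{Gol} conjectured that the analytic ranks $0$ and $1$ each occur for half of the twists. Kriz and Li \cite{KL} obtained a positive proportion of each when $E$ has a rational $3$-isogeny. Smith \cite{Smi} has since proved the analogue of the full conjecture for $2^\infty$-Selmer coranks, and OpenAI \cite{OA} has announced the converse theorem that yields the conjecture itself (see also \cite{BT}).

These results describe the twists of rank at most one. Much less is understood about the twists that carry two independent points. A twist $E^{(d)}$ with a pair of points $(P,Q)$ amounts to a rational point on
\[
z^2=f(x_1)f(x_2),
\]
whose smooth minimal model is the K3 surface $X=\Kum(E\times E)$. The question of which local behaviour such triples $(d,P,Q)$ can have is therefore a case of the basic conjecture on the arithmetic of K3 surfaces.

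\begin{conjecture}[Skorobogatov \cite{Sko}]\label{conj:sko}
For a K3 surface $X$ over a number field $K$, the set $X(K)$ is dense in the Brauer--Manin set $X(\mathbb{A}_K)^{\mathrm{Br}}$.
\end{conjecture}

One says that $X$ satisfies \emph{weak approximation} if $X(K)$ is dense in $\prod_vX(K_v)$. It satisfies \emph{weak weak approximation} if this holds once finitely many places are left out of the product. We are not aware of any earlier example of a K3 surface with a rational point for which Conjecture \ref{conj:sko}, or even weak weak approximation, has been proved. Our first main result provides one.

\begin{theorem}[Theorem \ref{thm:WA}]\label{thm:introWA}
Let $E:y^2=x^3-x$. The K3 surface $\Kum(E\times E)$ satisfies weak approximation over $\Q(i)$. In particular, Conjecture \ref{conj:sko} holds for this surface.
\end{theorem}

In terms of twists, the theorem says that there is no constraint at all on the local positions of two independent points.

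\begin{corollary}[\S\ref{sec:twists}]\label{cor:twists}
Let $K=\Q(i)$ and $E:y^2=x^3-x$. For each $v$ in a finite set $S$ of places of $K$, choose $d_v\in K_v^\times$ and a non-empty open set $W_v\subseteq E^{(d_v)}(K_v)^2$. Then for infinitely many $d\in K^\times/K^{\times2}$ there exist
\begin{enumerate}
\item points $P,Q\in E^{(d)}(K)$ that are linearly independent over $\Z[i]$, and
\item $K_v$-isomorphisms $\iota_v:E^{(d)}\to E^{(d_v)}$ of the form $(x,y)\mapsto(x,c_vy)$, for $v\in S$,
\end{enumerate}
such that $(\iota_vP,\iota_vQ)\in W_v$ for all $v\in S$.
\end{corollary}

Our second main result treats two further curves with complex multiplication. The first is the Mordell curve of conductor $144$, a member of the sextic twist family studied in \cite{KL}.

\begin{theorem}[Theorem \ref{thm:CM} and Example \ref{exa:CM}]\label{thm:introCM}
Let $(K,E,n)$ be one of
\[
(\Q(\sqrt{-3}),\ y^2=x^3-1,\ 6),\qquad (\Q(\sqrt{-7}),\ y^2=x^3-35x-98,\ 14),
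\]
and let $X=\Kum(E\times E)$. Then $X(K)$ is dense in $X(\C)\times\prod_{v\nmid n\infty}X(K_v)$. In particular, $X$ satisfies weak weak approximation over $K$.
\end{theorem}

\begin{remark}
All results of this paper are unconditional. They use neither the finiteness of Tate--Shafarevich groups nor the works on Goldfeld's conjecture cited above, and they make no assertion about analytic ranks.
\end{remark}

\subsection{Approximation of cyclic points}

Both theorems come from one criterion. Suppose that $K$ is $\Q$ or an imaginary quadratic field, that its ring of integers $\OO$ acts on $E$, and that $E[2]\subseteq E(K)$. At a finite place $v$, the group $E^{(d)}(K_v)$ is a module over the profinite completion $\Oh$ of $\OO$. We call a local point $(d,P,Q)$ of $X$ \emph{cyclic} if $P$ and $Q$ generate a cyclic $\Oh$-submodule of $E^{(d)}(K_v)/E[2]$. We call $v$ \emph{regular} if it is odd, unramified over $\Q$, of norm greater than $3$, and of good reduction for $E$.

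\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intromain}
Given cyclic points $x_v\in X(K_v)$ at finitely many regular places $v$, there is a point of $X(K)$ arbitrarily close to every $x_v$.
\end{theorem}

The hypothesis is imposed at each place separately. The pair is not required to generate a cyclic submodule of the \emph{product} of the local groups, and it rarely does when there are many places. If $E$ has complex multiplication over $K$, then every local point at a regular place is cyclic. This leads to Theorem \ref{thm:introCM}. For Theorem \ref{thm:introWA} we also have to treat the place $1+i$, where we use two explicit points on the twist by $145$.

\subsection{A by-product: elliptic curves over $\Q$}

Over $\Q$ the criterion needs no complex multiplication.

\begin{theorem}[Theorem \ref{thm:Q}]\label{thm:introQ}
Let $E/\Q$ be an elliptic curve with $E[2]\subseteq E(\Q)$, and let $X=\Kum(E\times E)$. Let $\mathcal{P}$ be the set of primes $p\ge5$ of good reduction such that neither the reduction of $E$ nor its quadratic twist has a subgroup $(\Z/m)^2$ of $\F_p$-points with $m\ge3$. Then $\mathcal{P}$ is infinite, and $X(\Q)$ is dense in $\prod_{p\in\mathcal{P}}X(\Q_p)$.
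\end{theorem}

\begin{remark}
Theorem \ref{thm:introQ} falls short of weak weak approximation over $\Q$, because infinitely many primes lie outside $\mathcal{P}$. At those primes our criterion applies only to the cyclic points.
\end{remark}

\subsection{Comparison with previous work on rational points of K3 surfaces}
\begin{enumerate}
\item Elliptic fibrations were used to prove real density by Kuwata--Wang \cite{KW}, potential Zariski density by Bogomolov--Tschinkel \cite{BoT}, and the Hilbert property by Corvaja--Zannier \cite{CZ} and Demeio \cite{Dem}. Weak weak approximation implies the Hilbert property \cite[\S3.5]{Ser}.
\item Swinnerton-Dyer \cite{SD} proved $2$-adic density on certain diagonal quartic surfaces.
\item The closest earlier work is that of Pannekoek \cite{Pan}. He proved $p$-adic density for surfaces $\Kum(E\times E)$ over $\Q$, at single primes and at certain finite sets of primes. The idea of exploiting topologically cyclic local groups is his. What we add is a way to move one local coordinate while keeping others fixed, so that common factors in the orders of the local groups do no harm.
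\item The descent method of Skorobogatov--Swinnerton-Dyer \cite{SSD} concerns the Hasse principle for twisted Kummer surfaces, and assumes that Tate--Shafarevich groups are finite. It does not approximate a given local point.
\item Bourgain--Gamburd--Sarnak \cite{BGS} approached strong approximation on the Markoff surface through the orbits of its automorphism group, and Meiri--Puder \cite{MP} passed to several primes by group theory. We take the same general approach. The main difficulty there is the possible existence of small orbits modulo $p$, which in our setting is removed by complex multiplication.
\end{enumerate}

\subsection{Strategy of the proof}

The group $\SL_2(\OO)$ acts on $X$. Hence the closure of $X(K)$ in a finite product of spaces $X(K_v)$ is stable under the completion $\SL_2(\Oh)=\prod_w\SL_2(\OO_w)$. The factor $\SL_2(\OO_w)$ is transitive on the $K_w$-points of the exceptional curve $R$ above the origin of $E\times E$. By the Hasse bound and the rationality of $E[2]$, the same factor acts trivially on $X(K_v)$ when $w$ is odd and $v\ne w$ is a regular place of no larger norm.

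We next construct an automorphism of $X$, not induced from $E\times E$, that carries the image of $E\times\{0\}$ onto $R$. After adjoining it, the normal closure of $\SL_2(\OO_w)$ still acts trivially at the smaller places. At $w$, however, it now has a single orbit containing all cyclic points. Starting from one rational point, we can therefore adjust its coordinates one after another, in order of increasing norm.

\subsection{Structure of the paper}

In \S\ref{sec:cyclic} we prove the criterion (Theorem \ref{thm:intromain}). In \S\ref{sec:CM} we apply it to curves with complex multiplication and add the complex place (Theorem \ref{thm:introCM}). In \S\ref{sec:congruent} we treat the dyadic place for the congruent number curve (Theorem \ref{thm:introWA} and Corollary \ref{cor:twists}). In \S\ref{sec:Q} we turn to curves over $\Q$ (Theorem \ref{thm:introQ}).

\section{Approximation of cyclic points}\label{sec:cyclic}

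\subsection{Notations and conventions}\label{sec:notation}

Let $K$ be $\Q$ or an imaginary quadratic field, with ring of integers $\OO$. We identify finite places $v$ with non-zero prime ideals of $\OO$. We write $\OO_v$ for the completion, $\Nm v$ for the size of the residue field, and $\Oh=\prod_v\OO_v$. A place is \emph{odd} if it is finite and does not divide $2$.

Throughout, $E:y^2=f(x)$ is an elliptic curve over $K$ with $E[2]\subseteq E(K)$, equipped with a ring embedding $\OO\to\End_K(E)$. The embedding is normalized so that $a\in\OO$ acts on $\Lie E$ as multiplication by $a$. For a field $F\supseteq K$ and $d\in F^\times$, we identify $E^{(d)}$ with $E$ over $F(\sqrt d)$. The resulting action of $\OO$ on $E^{(d)}$ is defined over $F$, and $E^{(d)}[2]=E[2]$.

Let $A=E\times E$. The K3 surface $X=\Kum(A)$ is the quotient by $\pm1$ of the blow-up of $A$ at $A[2]$. For $(s,t)\in A[2]$, let $R_{s,t}\subset X$ be the corresponding exceptional curve, and put $R=R_{0,0}$. Each $R_{s,t}$ is identified with $\PP(\Lie A)=\PP^1_K$. Let $X^\circ$ be the complement of these sixteen curves. Since $A\smallsetminus A[2]\to X^\circ$ is a torsor under $\pm1$, we have
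\begin{equation}\label{eq:points}
X^\circ(F)=\coprod_{d\in F^\times/F^{\times2}}\bigl(E^{(d)}(F)^2\smallsetminus E[2]^2\bigr)/\pm1 .
\end{equation}
We write such a point as $(d,P,Q)$. If $F$ is a local field, the maps $E^{(d)}(F)^2\smallsetminus E[2]^2\to X^\circ(F)$ are continuous and open, because they come from \'etale morphisms.

For a finite place $v$ and $d\in K_v^\times$, the group $M=E^{(d)}(K_v)$ is profinite, and the subgroups $nM$ form a basis of open neighbourhoods of $0$. So $M$ is a topological $\Oh$-module, and $M=\prod_wM_w$ with $M_w$ an $\OO_w$-module. We call $M_w$ the \emph{$w$-part} of $M$.

For a finite set $T$ of finite places, $\Omega_T$ denotes the closure of $X(K)$ in $\prod_{v\in T}X(K_v)$.

\subsection{Main theorem}

\begin{definition}
A finite place $v$ is \emph{regular} if it is odd, it is unramified over $\Q$, $\Nm v>3$, and $E$ has good reduction at $v$.

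For any finite place $v$, a point of $X(K_v)$ is \emph{cyclic} if it lies on some $R_{s,t}$, or if it equals $(d,P,Q)$ where the images of $P$ and $Q$ generate a cyclic $\Oh$-submodule of $E^{(d)}(K_v)/E[2]$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $S$ be a finite set of regular places, and let $x_v\in X(K_v)$ be cyclic for each $v\in S$. Then $(x_v)_{v\in S}\in\Omega_S$.
\end{theorem}

\subsection{Rational curves and automorphisms}

The group $\SL_2(\OO)$ acts on $A$ through its action on column vectors, and $A[2]$ acts by translations. Both actions preserve $A[2]$ and commute with $-1$, so they induce automorphisms of $X$ over $K$.

For $s,t\in E[2]$, let $C_t$, $D_s$ and $\Delta$ be the images in $X$ of the strict transforms of $E\times\{t\}$, $\{s\}\times E$ and the diagonal. Each is isomorphic to $E/\pm1=\PP^1_K$. Like every smooth rational curve on a K3 surface, each has self-intersection $-2$. On $A$, these nine elliptic curves meet only at points of $A[2]$, and they do so transversally. Hence the curves $C_t$, $D_s$, $\Delta$ are pairwise disjoint, and
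\begin{equation}\label{eq:intersections}
C_{t'}\cdot R_{s,t}=\delta_{t,t'},\qquad D_{s'}\cdot R_{s,t}=\delta_{s,s'},\qquad \Delta\cdot R_{s,t}=\delta_{s,t}.
\end{equation}
We call the $24$ curves $R_{s,t}$, $C_t$, $D_s$ the \emph{standard curves}. Their union is connected, and their intersection points are $K$-rational.

\begin{lemma}\label{lem:sigma}
There is an automorphism $\sigma$ of $X$, defined over $K$, with $\sigma(C_0)=R$.
\end{lemma}

\begin{proof}
Choose distinct non-zero $t_1,t_2\in E[2]$. Put $I=\{0,t_1\}$, $J=\{0,t_2\}$ and
\[
\Phi=\sum_{s\in I}D_s+\sum_{t\in J}C_t+\sum_{(s,t)\in I\times J}R_{s,t}.
\]
By \eqref{eq:intersections}, $\Phi$ is a cycle of eight $(-2)$-curves, and it has intersection number $0$ with each of its components. So $\Phi$ is nef and $\Phi^2=0$. We also find
\[
\Phi\cdot\Delta=|I\cap J|=1,\qquad \Phi\cdot R_{t_2,0}=C_0\cdot R_{t_2,0}=1.
\]
On a K3 surface over an algebraically closed field of characteristic zero, a non-zero nef divisor of square zero is base point free and is linearly equivalent to a multiple of a smooth curve of genus one \cite[Chapter 2, Proposition 3.10]{Huy}. The multiple is $1$ here, because $\Phi\cdot\Delta=1$. Thus $|\Phi|$ defines a genus one fibration $X\to\PP^1$ over $K$, of which $\Delta$ and $R_{t_2,0}$ are sections.

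The translation of the generic fibre that takes the first section to the second is a birational self-map of $X$ over $K$. It is an automorphism, since a K3 surface is its own unique minimal model. It maps $\Delta$ onto $R_{t_2,0}$. We obtain $\sigma$ by precomposing it with $(P,Q)\mapsto(P,P+Q)$, which maps $C_0$ onto $\Delta$, and postcomposing it with translation by $(t_2,0)$.
\end{proof}

\begin{remark}
The fibration $|\Phi|$ is classical, and exists on the Kummer surface of any product of two elliptic curves \cite{Ogu}. On the square of a curve it has the additional section $\Delta$. See \cite{KK} for the automorphism groups of such surfaces over $\C$.
\end{remark}

Fix such a $\sigma$. Let $\Gamma$ be the group of automorphisms of $X$ generated by $\SL_2(\OO)$, $A[2]$ and $\sigma$. The map $(P,Q)\mapsto(-Q,P)$ sends $C_0$ to $D_0$. Applying translations to $R$, $C_0$ and $D_0$, we see that
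\begin{equation}\label{eq:standard}
\text{every standard curve has the form $\gamma(R)$ with $\gamma\in\Gamma$.}
\end{equation}

\subsection{The local groups}

\begin{lemma}\label{lem:local}
Let $v$ be a regular place above $p$, let $q=\Nm v$, and let $d\in K_v^\times$. Then
\[
E^{(d)}(K_v)\cong\OO_v\oplus B
\]
as $\Oh$-modules, where $B$ is finite of order prime to $p$ and contains $E[2]$. Moreover:
\begin{enumerate}
\item If $K_v(\sqrt d)/K_v$ is ramified, then $B=E[2]$. Otherwise $E^{(d)}$ has good reduction, and $B$ is the group of $\F_q$-points of its reduction.
\item If $w$ is odd and the $w$-part of $B$ is non-zero, then $\Nm w<q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=K_v(\sqrt d)$. Its ramification index $e$ over $\Q_p$ is at most $2$. We first show that the kernel of reduction $\hat E(\mathfrak{m}_L)$, a pro-$p$ group, has no $p$-torsion.

For $p\ge5$ this holds because $e<p-1$ \cite[IV.6.1]{Sil}. If $p=3$, regularity forces $K$ to be imaginary quadratic with $3$ inert. Then $E$ has supersingular reduction, by Deuring's criterion. As $3$ is a uniformizer of $K_v$, multiplication by $3$ on the formal group has the shape
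\[
[3](Z)=3Z+3Z^2h_1(Z)+Z^9h_2(Z),\qquad h_1,h_2\in\OO_v[[Z]].
\]
At an element of $\mathfrak{m}_L$ of valuation $k\ge1$, the first term has valuation $e+k$. The other two have valuations at least $e+2k$ and $9k$, which are larger. So the sum is non-zero.

Now regard $M=E^{(d)}(K_v)$ as a subgroup of $E(L)$, and put $M^1=M\cap\hat E(\mathfrak{m}_L)$. This is an open, torsion-free, pro-$p$ submodule of $M$. The logarithm maps it injectively and $\OO$-linearly onto a compact open subgroup of $\Lie E^{(d)}\cong K_v$. Since $\OO$ is dense in $\OO_v$, the image is a fractional ideal. Hence $M^1\cong\OO_v$.

Suppose $L/K_v$ is ramified. Its non-trivial automorphism acts as $-1$ on $M$ and trivially on the residue field. So every point of $M$ reduces to a point killed by $2$. Since $E[2]\subseteq M$ and $p$ is odd, we get $M=M^1\oplus E[2]$.

Suppose instead that $L/K_v$ is unramified. Then $B=M/M^1$ is the group of $\F_q$-points of the reduction of $E^{(d)}$, and it contains $E[2]$. If $w$ is odd and $B_w\ne0$, then $|B_w|\ge\Nm w$. The Hasse bound gives
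\[
4\Nm w\le|B|\le(\sqrt q+1)^2<4q,
\]
which proves (2). Every prime of $\OO$ above $p$ has norm $q$, so (2) shows that $p\nmid|B|$. Therefore $M\cong M^1\oplus B$.
\end{proof}

\subsection{The action of $\SL_2(\Oh)$}

Let $v$ be any finite place. We extend the action of $\SL_2(\OO)$ on the set $X(K_v)$ to an action of $\SL_2(\Oh)$ as follows. Let $g\in\SL_2(\Oh)$.
\begin{itemize}
\item On $X^\circ(K_v)$, it acts through \eqref{eq:points} and the $\Oh$-module structure of each $E^{(d)}(K_v)$.
\item It sends $\ell\in R_{s,t}(K_v)=\PP^1(K_v)$ to $g_v\ell\in R_{g(s,t)}(K_v)$, where $g_v\in\SL_2(\OO_v)$ is the $v$-component of $g$.
\end{itemize}
For each $x\in X(K_v)$, the map $g\mapsto gx$ is continuous.

Let $\G$ be the group of permutations of $\prod_{v\nmid\infty}X(K_v)$ generated by $\Gamma$ and $\SL_2(\Oh)$. Its elements act coordinate by coordinate, so $\G$ acts on each factor and on each partial product. For a finite place $w$, define
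\[
\N_w=\text{the normal subgroup of $\G$ generated by the factor $\SL_2(\OO_w)$ of $\SL_2(\Oh)$.}
\]
We put no topology on $\G$ or on $\N_w$.

\begin{lemma}\label{lem:stable}
For every finite set $T$ of finite places, $\Omega_T$ is stable under $\G$.
\end{lemma}

\begin{proof}
The elements of $\Gamma$ are homeomorphisms that preserve $X(K)$, so they preserve $\Omega_T$. For every non-zero ideal $\mathfrak{a}$, the group $\SL_2(\OO/\mathfrak{a})$ is generated by elementary matrices. Hence $\SL_2(\OO)$ is dense in $\SL_2(\Oh)$. Given $x\in\Omega_T$ and $g\in\SL_2(\Oh)$, choose $g_n\in\SL_2(\OO)$ converging to $g$. Then $gx=\lim g_nx\in\Omega_T$.
\end{proof}

\begin{lemma}\label{lem:trivial}
Let $w$ be odd and let $v\ne w$ be a finite place. Suppose that $E^{(d)}(K_v)$ has trivial $w$-part for every $d\in K_v^\times$. Then $\N_w$ acts trivially on $X(K_v)$. This applies in particular when $v$ is regular and $\Nm v\le\Nm w$.
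\end{lemma}

\begin{proof}
An element of $\SL_2(\OO_w)$ acts trivially on $A[2]$ and on every $E^{(d)}(K_v)^2$, and its $v$-component is $1$. So it lies in the kernel of the action of $\G$ on $X(K_v)$. This kernel is normal, hence contains $\N_w$. The last assertion follows from Lemma \ref{lem:local}.
\end{proof}

\begin{lemma}\label{lem:euclid}
Let $v$ be a finite place and let $x\in X(K_v)$ be cyclic. Then $gx$ lies on a standard curve for some $g\in\SL_2(\Oh)$.
\end{lemma}

\begin{proof}
We may assume that $x=(d,P,Q)$. For each $w$, the $w$-parts of the images of $P$ and $Q$ in $E^{(d)}(K_v)/E[2]$ generate a cyclic module over the local ring $\OO_w$. One of the two therefore generates it, and the other is a multiple of that one. So some $g_w\in\SL_2(\OO_w)$ makes the second entry zero. For $g=(g_w)$ we obtain $g(P,Q)=(P',t)$ with $t\in E[2]$. Thus $gx\in C_t(K_v)$.
\end{proof}

\subsection{The principal orbit}

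The group $\SL_2(\OO_w)$ is transitive on $R(K_w)=\PP^1(K_w)$. Hence $R(K_w)$ is contained in a single orbit of $\N_w$ on $X(K_w)$. We call it the \emph{principal orbit} and denote it by $Y_w$.

\begin{proposition}\label{prop:orbit}
The principal orbit $Y_w$ is stable under $\G$, and it contains every cyclic point of $X(K_w)$.
\end{proposition}

\begin{proof}
Since $\N_w$ is normal in $\G$, the group $\G$ permutes the $\N_w$-orbits. By \eqref{eq:standard}, the $K_w$-points of any one standard curve therefore lie in a single orbit. Two standard curves that meet have a $K$-point in common, so they give the same orbit. As the union of the standard curves is connected, all their $K_w$-points lie in $Y_w$.

An element of $\G$ that sends one point of $Y_w$ into $Y_w$ must preserve $Y_w$. Now $\SL_2(\Oh)$ preserves $R(K_w)$, translation by $(s,t)$ sends $R$ to $R_{s,t}$, and $\sigma$ sends $C_0$ to $R$. So all generators of $\G$ preserve $Y_w$. The assertion about cyclic points now follows from Lemma \ref{lem:euclid}.
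\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

We prove a slightly stronger statement, which will be needed in \S\ref{sec:congruent}.

\begin{proposition}\label{prop:independence}
Let $S$ be a finite set of regular places. Let $S_0$ be a finite set of finite places, disjoint from $S$, such that $\N_w$ acts trivially on $X(K_v)$ for all $w\in S$ and $v\in S_0$. Suppose that $x\in X(K)$ lies in $Y_w$ for every $w\in S$. Then
\[
\prod_{v\in S_0}\{x\}\times\prod_{w\in S}Y_w\subseteq\Omega_{S_0\cup S}.
\]
\end{proposition}

\begin{proof}
Write $S=\{w_1,\dots,w_m\}$ with $\Nm w_1\le\dots\le\Nm w_m$, and choose targets $y_j\in Y_{w_j}$. For $0\le j\le m$ we construct a point $x^{(j)}\in\Omega_{S_0\cup S}$ such that
\begin{enumerate}
\item its coordinates at $S_0$ equal $x$;
\item its coordinate at $w_k$ equals $y_k$ for $k\le j$;
\item its coordinate at $w_k$ lies in $Y_{w_k}$ for all $k$.
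\end{enumerate}
Take $x^{(0)}$ to be the diagonal image of $x$. Given $x^{(j-1)}$, property (3) provides $n\in\N_{w_j}$ that moves its $w_j$-coordinate to $y_j$. Put $x^{(j)}=nx^{(j-1)}$. This point lies in $\Omega_{S_0\cup S}$ by Lemma \ref{lem:stable}. Property (1) persists by the hypothesis on $S_0$. By Lemma \ref{lem:trivial}, $n$ acts trivially on $X(K_{w_k})$ for $k<j$, which gives (2). Property (3) persists by Proposition \ref{prop:orbit}. The point $x^{(m)}$ is the required one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:independence} with $S_0=\emptyset$ and any $x\in R(K)$. It gives $\prod_{v\in S}Y_v\subseteq\Omega_S$. By Proposition \ref{prop:orbit}, $x_v\in Y_v$ for every $v\in S$.
\end{proof}

\section{Curves with complex multiplication}\label{sec:CM}

In this section $K$ is imaginary quadratic, and $E$ is as in \S\ref{sec:notation}. Since $E(\C)$ is the quotient of $\C$ by a fractional ideal of $K$, the $w$-primary torsion of $E$ is isomorphic to $K_w/\OO_w$ for each $w$. Its finite submodules are therefore the cyclic modules $E[w^n]\cong\OO/w^n$.

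\begin{lemma}\label{lem:allcyclic}
If $v$ is regular, then every point of $X(K_v)$ is cyclic. In particular $Y_v=X(K_v)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:local}, the $v$-part of $E^{(d)}(K_v)$ is $\OO_v$, and every other $w$-part is finite, hence cyclic. So $E^{(d)}(K_v)$ is a quotient of $\Oh$. The same is then true of $E^{(d)}(K_v)/E[2]$. Finitely generated ideals of $\Oh$ are principal, so any two elements of this quotient generate a cyclic submodule. The last assertion follows from Proposition \ref{prop:orbit}.
\end{proof}

\begin{lemma}\label{lem:complex}
Let $T$ be a non-empty finite set of finite places. If $X(K)$ is dense in $\prod_{v\in T}X(K_v)$, then it is dense in $X(\C)\times\prod_{v\in T}X(K_v)$.
\end{lemma}

\begin{proof}
Let $U\subseteq\prod_{v\in T}X(K_v)$ be non-empty and open. Each $E^{(d)}(K_v)$ has finite torsion, so the points $(d,P,Q)$ with $P$ of infinite order form a dense open subset of $X(K_v)$. Hence $U$ contains a point $x=(d,P,Q)\in X^\circ(K)$ with $P$ of infinite order. The map $g\mapsto gx$ is continuous on $\SL_2(\Oh)$. So there is a non-zero ideal $\mathfrak{a}$ whose principal congruence subgroup $H\subseteq\SL_2(\OO)$ satisfies $Hx\subseteq U$. It suffices to show that the orbit $H(P,Q)$ is dense in $E(\C)^2$.

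If $P'\in E(\C)$ has infinite order, then $\mathfrak{a}P'$ is dense in $E(\C)$. Indeed, its closure is an infinite closed subgroup stable under $\OO$. The Lie algebra of this closure is a non-zero real subspace of $\C$ stable under $\OO$, and so equals $\C$.

Let $Z$ be the closure of $H(P,Q)$; it is stable under $H$. It contains $(P,Q+aP)$ for all $a\in\mathfrak{a}$, so it contains $\{P\}\times E(\C)$. For any $Q'$ of infinite order, it then contains $(P+aQ',Q')$ for all $a\in\mathfrak{a}$, so it contains $E(\C)\times\{Q'\}$. Such $Q'$ are dense, and therefore $Z=E(\C)^2$.
\end{proof}

\begin{theorem}\label{thm:CM}
The set $X(K)$ is dense in $X(\C)\times\prod_{v\ \mathrm{regular}}X(K_v)$. In particular, $X$ satisfies weak weak approximation over $K$.
\end{theorem}

\begin{proof}
Combine Theorem \ref{thm:main} with Lemmas \ref{lem:allcyclic} and \ref{lem:complex}.
\end{proof}

\begin{example}\label{exa:CM}
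The curve $y^2=x^3-1$ has $j=0$, and its cubic splits over $\Q(\sqrt{-3})$. The curve
\[
y^2=x^3-35x-98=(x-7)(x^2+7x+14)
\]
has $j=-3375$ and discriminant $-2^{12}7^3$, and its cubic splits over $\Q(\sqrt{-7})$. Each curve has complex multiplication by the ring of integers of the field named. No place of norm $3$ is prime to $6$, and $3$ is inert in $\Q(\sqrt{-7})$. So the finite places prime to $6$, respectively $14$, are regular. This proves Theorem \ref{thm:introCM}.
\end{example}

\section{The congruent number curve}\label{sec:congruent}

In this section $K=\Q(i)$ and $E:y^2=x^3-x$. Every odd place is regular. We write $\pi=1+i$, and $v$ denotes the remaining finite place $(\pi)$. Thus $K_v=\Q_2(i)$, and we normalize its valuation so that $\pi$ has valuation $1$.

\subsection{The dyadic groups}

\begin{lemma}\label{lem:dyadic}
For every $d\in K_v^\times$ we have $E^{(d)}(K_v)\cong\OO_v\oplus E[\pi^n]$ for some $n\ge2$. If $d$ is not a square in $K_v$, then $n=2$.
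\end{lemma}

\begin{proof}
We claim that $E^{(d)}$ has additive reduction. The reduction is not multiplicative, because $j=1728$ is integral. Suppose it were good, and take an integral Weierstrass equation with good reduction. The reduced curve has $j=0$ in characteristic $2$, so it is supersingular and has no point of order $2$. The three $K_v$-rational points of order $2$ therefore lie in the kernel of reduction, and each of their $x$-coordinates has valuation at most $-2$. But these coordinates are the roots of a polynomial $4x^3+b_2x^2+2b_4x+b_6$ with integral coefficients. Their product $-b_6/4$ has valuation at least $-4$, a contradiction.

It follows that $E^{(d)}(K_v)$ has a pro-$2$ subgroup of index at most $4$, namely the points with non-singular reduction \cite[VII.6.1]{Sil}. Its odd part is thus an $\OO$-module of order at most $3$. Every odd prime of $\Z[i]$ has norm at least $5$, so the odd part is zero. Hence $E^{(d)}(K_v)$ is a finitely generated $\OO_v$-module, of rank one by the logarithm. Its torsion submodule is some $E[\pi^n]$, and it contains $E[2]=E[\pi^2]$.

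The point $(i,1-i)\in E(K)$ has order $4$, as its double is $(0,0)$. It generates an $\OO$-module containing $E[\pi^3]$, so $E[\pi^3]\subseteq E(K)$. If $d$ is not a square, the non-trivial automorphism of $K_v(\sqrt d)/K_v$ acts as $-1$ on $E^{(d)}(K_v)$ and as $+1$ on $E[\pi^3]$. The intersection of these two groups is then killed by $2$, and so $n=2$.
\end{proof}

\subsection{The twist by $145$}

When $d$ is a square in $K_v$, there are local points that are not cyclic. We reach them with one global twist.

\begin{lemma}\label{lem:145}
The group $E^{(145)}(K)$ is dense in $E^{(145)}(K_v)\cong E(K_v)$.
\end{lemma}

\begin{proof}
As $145\equiv1\pmod 8$, it is a square in $\Q_2$, and $(x,y)\mapsto(x,\sqrt{145}\,y)$ is an $\OO$-linear isomorphism $E^{(145)}(K_v)\to M=E(K_v)$. The points
\[
P_1=\Bigl(\frac{-12+i}{5},\ \frac{1+7i}{25}\Bigr),\qquad P_2=\Bigl(\frac{2i}{5},\ \frac{1-i}{25}\Bigr)
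\]
lie on $145y^2=x^3-x$. Indeed, both sides equal $(-1392+406i)/125$ at $P_1$, and $-58i/125$ at $P_2$.

Let $\kappa:M\to K_v^\times/K_v^{\times2}$ be the descent homomorphism \cite[X.1.4]{Sil}. It is given by $\kappa(x,y)=x$ for $x\ne0$, and $\kappa(0,0)=-1$. Multiplication by $i$ changes the sign of $x$, and $-1$ is a square in $K_v$. So $\kappa(iP)=\kappa(P)$ for all $P$, and $\kappa$ factors through $M/\pi M$. This quotient has order $4$ by Lemma \ref{lem:dyadic}.

Since $2i=\pi^2$, we have $\kappa(P_2)=5$. This is not a square in $K_v$, because $\Q_2(\sqrt5)/\Q_2$ is unramified and $K_v/\Q_2$ is totally ramified. The numbers $x(P_1)$ and $5x(P_1)$ are units congruent to $i$ modulo $2$. They are not squares either, since the square of a unit of $\OO_v$ is congruent to $1$ modulo $2$. Thus $\kappa(P_1)$ and $\kappa(P_2)$ generate a group of order $4$, and $P_1,P_2$ generate $M/\pi M$. By Nakayama's lemma they generate $M$ over $\OO_v$. Therefore $\OO P_1+\OO P_2$ is dense in $M$.
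\end{proof}

\begin{proposition}\label{prop:dyadic}
The set $X(K)$ is dense in $X(K_v)$.
\end{proposition}

\begin{proof}
Each standard curve is isomorphic to $\PP^1_K$, so its $K_v$-points lie in $\Omega_{\{v\}}$. By Lemmas \ref{lem:stable} and \ref{lem:euclid}, all cyclic points lie in $\Omega_{\{v\}}$. Now let $x=(d,P,Q)\in X^\circ(K_v)$. If $d$ is not a square, then $E^{(d)}(K_v)/E[2]\cong\OO_v$ by Lemma \ref{lem:dyadic}, so $x$ is cyclic. If $d$ is a square, then by Lemma \ref{lem:145} the point $x$ is a limit of points $(145,P',Q')$ with $P',Q'\in E^{(145)}(K)$.
\end{proof}

\subsection{Weak approximation}

\begin{theorem}\label{thm:WA}
The set $X(K)$ is dense in $X(\mathbb{A}_K)$.
\end{theorem}

\begin{proof}
Let $S$ be a finite set of odd places. By Lemmas \ref{lem:dyadic} and \ref{lem:trivial}, $\N_w$ acts trivially on $X(K_v)$ for each $w\in S$. By Lemma \ref{lem:allcyclic}, $Y_w=X(K_w)$ for each $w\in S$. So Proposition \ref{prop:independence} applies with $S_0=\{v\}$ and with every $x\in X(K)$. It gives
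\[
X(K)\times\prod_{w\in S}X(K_w)\subseteq\Omega_{\{v\}\cup S}.
\]
The right-hand side is closed. By Proposition \ref{prop:dyadic} it is therefore all of $X(K_v)\times\prod_{w\in S}X(K_w)$. Lemma \ref{lem:complex} adds the complex place.
\end{proof}

Since $X(K)\subseteq X(\mathbb{A}_K)^{\mathrm{Br}}\subseteq X(\mathbb{A}_K)$, Conjecture \ref{conj:sko} follows for $X$. This proves Theorem \ref{thm:introWA}.

\subsection{The proof of Corollary \ref{cor:twists}}\label{sec:twists}

We impose conditions at three more odd places. Choose an odd prime $w_1=(\lambda)$ outside $S$. Choose an odd prime $w_2\notin S\cup\{w_1\}$ that splits completely in $K(E[\lambda])$, and any odd prime $w_3\notin S\cup\{w_1,w_2\}$. For $j=1,2$, put $M_j=E(K_{w_j})$. By Lemma \ref{lem:local}, the $w_1$-part of $M_1$ is $\OO_{w_1}$, and the $w_1$-part of $M_2$ is finite and non-zero. So $\lambda M_j$ is a proper open subgroup of $M_j$. Set $d_{w_1}=d_{w_2}=1$ and
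\[
W_{w_1}=(M_1\smallsetminus\lambda M_1)\times\lambda M_1,\qquad W_{w_2}=\lambda M_2\times(M_2\smallsetminus\lambda M_2).
\]
At $w_3$, let $d_{w_3}$ be a uniformizer and impose no condition on the pair.

After removing $E[2]^2$, each of the sets $W$ maps onto a non-empty open set of local points of $X^\circ$. Theorem \ref{thm:WA} and \eqref{eq:points} now give $(d,P,Q)\in X^\circ(K)$, together with isomorphisms of the required form, that satisfy all the conditions.

Suppose $aP+bQ=0$ with $a,b\in\OO$. The condition at $w_1$ gives $\lambda\mid a$, and the condition at $w_2$ gives $\lambda\mid b$. By Lemma \ref{lem:local} at $w_3$, the torsion of $E^{(d)}(K)$ is $E[2]$, so we may divide the relation by $\lambda$. Repeating this shows that $a=b=0$. Hence $P$ and $Q$ are independent over $\OO$. Finally, $d$ has odd valuation at $w_3$, so varying $w_3$ produces infinitely many classes $d$. \qed

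\section{Elliptic curves over $\Q$}\label{sec:Q}

In this section $K=\Q$, and $E$ is any elliptic curve with $E[2]\subseteq E(\Q)$. The regular places are the primes $p\ge5$ of good reduction. Let $\mathcal{P}$ be the subset defined in Theorem \ref{thm:introQ}.

\begin{theorem}\label{thm:Q}
The set $X(\Q)$ is dense in $\prod_{p\in\mathcal{P}}X(\Q_p)$. The set $\mathcal{P}$ contains every prime $p\ge5$ of good supersingular reduction, and is infinite.
\end{theorem}

\begin{proof}
Let $p\in\mathcal{P}$ and $d\in\Q_p^\times$. By Lemma \ref{lem:local} we have $E^{(d)}(\Q_p)\cong\Z_p\oplus B$, where $p\nmid|B|$ and $B$ contains no $(\Z/m)^2$ with $m\ge3$. Since $B$ is generated by two elements and contains $E[2]$, it is isomorphic to $\Z/2\times\Z/2n$ for some $n$. So $E^{(d)}(\Q_p)/E[2]\cong\Z_p\oplus\Z/n$ is a quotient of $\widehat\Z$, and every point of $X(\Q_p)$ is cyclic. The density statement now follows from Theorem \ref{thm:main}.

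If $p\ge5$ is supersingular, then the reduction of $E$ and its quadratic twist both have $p+1$ points. A subgroup $(\Z/m)^2$ forces $m\mid p+1$, and the Weil pairing gives $m\mid p-1$. Hence $m\le2$ and $p\in\mathcal{P}$. By Elkies \cite{Elk}, every elliptic curve over $\Q$ has infinitely many supersingular primes.
\end{proof}

\begin{example}
The curve $y^2=x^3-x$ is supersingular at every $p\equiv3\pmod4$. So the rational points of its Kummer surface are dense in $\prod X(\Q_p)$, where $p$ runs over all primes $p\equiv3\pmod4$ with $p\ge7$. This set of primes has density $1/2$.
\end{example}

\end{document}
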